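\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\HH{\mathcal H}
\def\VV{\mathcal V}
\def\GG{\mathcal G}
\def\m{\mathfrak m}
\def\na{\nabla}
\def\De{\Delta}
\def\de{\delta}
\def\ep{\epsilon}
\def\ka{\kappa}
\def\La{\Lambda}
\def\Th{\Theta}
\def\si{\sigma}
\def\lan{\langle}
\def\ran{\rangle}
\def\Ric{\mathrm{Ric}}
\def\Vol{\mathrm{Vol}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title[Compactness and regularity of minimal hypersurfaces]
{Compactness and regularity of minimal hypersurfaces in manifolds of Ricci curvature bounded below}
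\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we extend Allard's theory of minimal hypersurfaces to manifolds with only a lower bound on Ricci curvature. No minimizing or stability property is assumed. We prove a monotonicity formula, with a loss of optimal order for varifolds, and an $\ep$-regularity theorem. A Gromov-Hausdorff limit of minimal hypersurfaces with bounded renormalized area is shown to be a stationary integral varifold wherever the limit space and its measure are smooth, even under collapsing. In an arbitrary non-collapsed limit space it is rectifiable with integer multiplicity, it has conical blow-ups at every point, and it is a manifold on an open dense set.
\end{abstract}

\maketitle

\section{Introduction}

Let $N_i$ be complete $(n+1)$-dimensional Riemannian manifolds with $\Ric\ge-n\ka^2$, let $p_i\in N_i$, and put $c_i=\Vol(B_1(p_i))$. Suppose that $(N_i,p_i,\Vol/c_i)$ has the pointed measured Gromov-Hausdorff limit $(X,p,\m)$. In each $B_R(p_i)$ we take a minimal hypersurface, or more generally an integral $n$-varifold $V_i$ with mean curvature $|H|\le\La$, and we assume
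\begin{equation}\label{mass}
\sup_i\|V_i\|(B_R(p_i))/c_i<\infty.
\end{equation}
Along a subsequence, $\|V_i\|/c_i$ converges to a measure $\mu$ on $B_R(p)$, and the supports converge to $M=\spt\mu$. If $\inf_ic_i>0$, the limit is called non-collapsed. In that case we replace $c_i$ by $1$, so that $\m=\HH^{n+1}$.

Our aim is to describe $\mu$ and $M$. In a fixed manifold this is done by the monotonicity formula and by the compactness and regularity theorems of Allard \cite{Al}. These rest on Hessian comparison for the distance function, and therefore on sectional curvature (see \cite{ACSN} for a version with two-sided bounds). Under a lower Ricci bound, compactness and regularity have been established for \emph{area-minimizing} hypersurfaces by Ding \cite{D1} and Mondino-Semola \cite{MS}, using comparison with competitors.

For general minimal hypersurfaces, Ding \cite{D2} studied $M$ in the setting \eqref{mass}. He proved that the Laplacian comparison for the distance from the hypersurface survives in the limit, and deduced a Frankel property when $M$ is assumed to be a cone. This comparison sees neither multiplicity nor the balance of forces: it holds for three half-lines in $\R^2$ meeting at any angles less than $\pi$. To our knowledge, it has remained unknown whether $\mu$ is stationary, or even rectifiable, when $X=\R^{n+1}$.

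We begin with the monotonicity formula. For a varifold $V$ we write
$$\Th(x,r)=\frac{\|V\|(B_r(x))}{\omega_nr^n},\qquad \VV(x,r)=\frac{\Vol(B_r(x))}{v_\ka(r)},$$
where $v_\ka(r)$ is the volume of an $r$-ball in the $(n+1)$-dimensional space form of curvature $-\ka^2$. We use the same notation for $\mu$ in a non-collapsed limit.

\begin{theorem}\label{Mono}
Let $N^{n+1}$ be complete with $\Ric\ge-n\ka^2$. Let $V$ be an $n$-varifold in $B_R(x)$ with $|H|\le\La$, where $\ka R,\La R\le1$.
\begin{itemize}
\item[i)] There is $C=C(n)$ such that for all $0<r\le R$
\begin{equation}\label{mono}
\Th(x,r)\le C\exp\left(C\sqrt{\log\frac Rr\cdot\log\frac{\VV(x,r)}{\VV(x,R)}}\,\right)\Th(x,R).
\end{equation}
\item[ii)] For each $\ep>0$ there is $\de=\de(n,\ep)>0$ such that if $(\ka+\La)R\le\de$ and $\VV(x,2R)\ge(1-\de)\VV(x,R)$, then $\Th(x,r)\le(1+\ep)\Th(x,R)$ for $\ep R\le r\le R$.
\end{itemize}
\end{theorem}

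Since $\VV\le1$, in a non-collapsed ball the factor in \eqref{mono} grows more slowly than any power of $R/r$. The Appendix shows that the rate $\exp(C\sqrt{\log(R/r)})$ is attained by stationary varifolds. These examples are not rectifiable, and we do not know whether the factor is needed for integral varifolds. An asymptotic monotonicity formula was obtained earlier by Ding-Jost-Xin \cite{DJX} under quadratic decay of the full curvature tensor.

The second result is the compactness theorem. It allows collapsing.

\begin{theorem}\label{Smooth}
Let $X,\m,\mu$ be as in the first paragraph. Suppose that an open set $U\subset B_R(p)$ is locally isometric to a smooth Riemannian manifold of dimension $k\ge1$, and that $\m=e^{-f}\HH^k$ on $U$ with $f$ smooth. Then $\mu=e^{-f}\|W\|$ on $U$ for an integral $(k-1)$-varifold $W$, and
\begin{equation}\label{stat}
\left|\int\left(\dv_WY-\lan\na f,Y\ran\right)d\mu\right|\le\La\int|Y|\,d\mu
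\end{equation}
for all smooth vector fields $Y$ with compact support in $U$. In particular, if the $V_i$ are stationary, then $W$ is stationary for the area weighted by $e^{-f}$.
\end{theorem}

The third result is the regularity theorem.

\begin{theorem}\label{Reg}
For $\ep,\alpha\in(0,1)$ there is $\de=\de(n,\ep,\alpha)>0$ with the following property. Let $N^{n+1}$ be complete with $\Ric\ge-n\de^2$ and $\Vol(B_1(p))\ge(1-\de)\omega_{n+1}$. Let $V$ be an integral $n$-varifold in $B_1(p)$ with $|H|\le\de$, $p\in M=\spt\|V\|$ and $\Th(p,1)\le1+\de$. Then
$$|\Th(y,r)-1|\le\ep,\qquad d_{GH}\big(M\cap B_r(y),B_r(0^n)\big)\le\ep r$$
whenever $y\in M$ and $d(p,y)+r\le3/4$. Moreover, $M\cap B_{1/2}(p)$ lies in a subset of $M$ which is $\alpha$-bi-H\"older homeomorphic to $B_1(0^n)$, with constants depending only on $n,\alpha$.
\end{theorem}

Here $M$ carries the ambient distance. For $N'\times\{0\}\subset N'\times\R$ the statement reduces to the Reifenberg theorem of Cheeger-Colding \cite{CCo1} for $N'$, so a uniform $C^1$-estimate cannot hold. Finally, we describe $M$ in singular spaces.

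\begin{theorem}\label{Struct}
Let $X,\mu,M$ be as in the first paragraph, with $X$ non-collapsed.
\begin{itemize}
\item[i)] $M$ is countably $n$-rectifiable, and $\mu=\theta\,\HH^n\llcorner M$, where $\theta$ is a positive integer a.e.
\item[ii)] For all $x\in M$ outside a set of Hausdorff dimension $\le n-1$, the density $\lim_{r\to0}\Th(x,r)$ exists in $(0,\infty)$, and every blow-up of $\mu$ at $x$ is a stationary integral cone in $\R^{n+1}$.
\item[iii)] For every $x\in M$ there is a set $\mathcal J\subset\mathbb N$ of density one with the following property. Along $\mathcal J$, the sequence $\big(X,2^jd,x,\mu/\mu(B_{2^{-j}}(x))\big)$ is precompact, and each limit is a metric cone $CZ$ with a measure of the form $\rho^{n-1}d\rho\otimes\mu_Z$.
\item[iv)] An open dense subset of $M$ is locally bi-H\"older homeomorphic to $\R^n$.
\end{itemize}
\end{theorem}

All four theorems come from one estimate. Let $\nu$ be the unit normal of $V$, and solve $u-\De u=\|V\|$. We show that
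$$\Hess u=A-\nu\otimes\nu\,\|V\|,$$
where $A$ is square integrable, and that $\int|A|^2+\Ric(\na u,\na u)$ is controlled by the mass of $V$. Consequently the integral of $\Hess h(\nu,\nu)$ \emph{over the hypersurface}, for a harmonic function $h$, is controlled by the \emph{ambient} integral of $|\Hess h|^2+\Ric(\na h,\na h)$. This is the quantity that Cheeger-Colding theory makes small, so the estimate takes the place of Hessian comparison. Integrality follows because the jumps of $\na u$ have integer length.

The closest earlier idea is due to Deng \cite{De}. He applied the Bochner formula to a balayage potential of the area measure of a smooth closed hypersurface, and proved an $L^2$ Michael-Simon inequality under $\Ric\ge0$ and Euclidean volume growth. That the second fundamental form enters Reilly's formula with opposite signs on the two sides of a hypersurface was exploited by Choi-Wang \cite{CW}. Our use of a positive tensor with controlled divergence is in the spirit of Serre \cite{Se}.

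The paper is arranged in the following way. In \S3 we prove the Hessian estimate, and in \S4 the monotonicity formula. Limits in smooth spaces are treated in \S5, regularity in \S6, and limits in singular spaces in \S7.

\section{Preliminary}

Let $(N,g)$ be a complete connected manifold of dimension $n+1\ge2$ with $\Ric_\ka:=\Ric+n\ka^2g\ge0$. For $\ka\le1$ and balls of radius at most $2$, we use the following standard tools: Bishop-Gromov comparison, the Neumann-Poincar\'e inequality, the mean value inequality for subharmonic functions, the Sobolev inequality
\begin{equation}\label{Sob}
\left(\fint_{B_1}|w|^{2\chi}\right)^{1/\chi}\le C\fint_{B_1}\left(|\na w|^2+w^2\right),\qquad w\in W_0^{1,2}(B_1),\quad\chi=\chi(n)>1
\end{equation}
(see \cite{SC} for these), the Cheng-Yau gradient estimate \cite{CY}, and the cut-off functions with bounded gradient and Laplacian of \cite{CC}. The constants depend only on $n$ and on the ratios of the radii involved. By considering $w+ct^2$ and $w\cos t$ on $N\times\R$, the mean value inequality extends to $\De w\ge-\de$, and the gradient estimate extends to $\De w=\mathrm{const}$ and to $\De w=w$.

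For a function $h$ with constant Laplacian we put
$$E_h=\Hess h-\frac{\De h}{n+1}g,\qquad e(h)=|E_h|^2+\Ric_\ka(\na h,\na h)+n\ka^2|\na h|^2.$$
The Bochner formula gives
\begin{equation}\label{Boch}
\dv E_h=\Ric(\na h),\qquad \De\left(\frac{|\na h|^2}2-\frac{h\De h}{n+1}\right)=e(h)-2n\ka^2|\na h|^2.
\end{equation}
Hence bounds on $h$ and $\De h$ imply interior bounds on $|\na h|$ and $\fint e(h)$. For a harmonic map $h=(h^1,\dots,h^k)$ we write $e(h)=\sum_ae(h^a)$ and $G(h)^{ab}=\lan\na h^a,\na h^b\ran$. Then $|\na G(h)|^2\le C|\na h|^2e(h)$.

For functions on converging balls in $N_i\to X$, with the renormalized measures, we use three facts from \cite{H,AH}.
\begin{itemize}
\item[(C1)] A sequence bounded in $W^{1,2}$ subconverges strongly in $L^2_{loc}$.
\item[(C2)] If $w_i\to w$ and $w_i'\to w'$ uniformly, with uniformly bounded gradients and Laplacians, then $\lan\na w_i,\na w_i'\ran\to\lan\na w,\na w'\ran$ strongly and $\De w_i\to\De w$ weakly in $L^2_{loc}$.
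\item[(C3)] A harmonic function on a ball in $X$ is, on each smaller concentric ball, the uniform limit of harmonic functions on a subsequence of the $N_i$.
\end{itemize}

For non-collapsed limits we use the following results of \cite{C,CCo1}. Volumes of balls converge. A ball of almost maximal volume with almost nonnegative Ricci curvature is Gromov-Hausdorff close to a Euclidean ball. Every tangent cone is a metric cone. The points which are not regular form a set $\mathcal S$ of dimension $\le n-1$, where $x$ is regular if $\VV(x,r)\to1$ as $r\to0$.

If such a limit with $\ka_i\to0$ is a cone $CZ$, then $Z$ is a compact $\mathrm{RCD}^*(n-1,n)$ space \cite{K}. So its eigenfunctions $\zeta$ are continuous and span a dense subspace of $C^0(Z)$. Each of them extends to a harmonic function $\rho^\alpha\zeta$ on $CZ$ for some $\alpha\ge0$.

We also need the intrinsic Reifenberg theorem (\cite[Appendix 1]{CCo1}, see also \cite{KM}). For $\alpha<1$ there is $\ep(n,\alpha)>0$ with the following property. Suppose that in a complete metric space $d_{GH}(B_r(y),B_r(0^n))\le\ep r$ whenever $d(z,y)+r\le1$. Then $B_\alpha(z)$ lies in the image of an $\alpha$-bi-H\"older embedding of $B_1(0^n)$, with constants depending only on $n,\alpha$.

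An $n$-varifold $V$ in $N$ is a Radon measure on pairs $(x,\pm\nu)$ with $\nu\in T_xN$, $|\nu|=1$. Its weight is $\|V\|$. We put $\dv_\nu Y=\dv Y-\lan\na_\nu Y,\nu\ran$. The condition $|H|\le\La$ means that $\int\dv_\nu Y\,dV=-\int\lan H,Y\ran\,d\|V\|$ for all compactly supported $Y$, with a field $H$ bounded by $\La$.

The equality case of the Euclidean monotonicity formula and Allard's regularity theorem \cite{Al,S} have the following consequences. Let $W$ be a stationary integral $n$-varifold in $B_R(0)\subset\R^{n+1}$, with $0\in\spt\|W\|$ and with density $\ge a>0$ on its support.
\begin{itemize}
\item[(A1)] If $\Th(0,R)\le a$, then $W$ is a flat disc of multiplicity $a$.
\item[(A2)] There is $\eta_0(n)\in(0,1)$ such that if $R=\infty$ and $\Th(0,r)\le(1+\eta_0)a$ for all large $r$, then $W$ is a hyperplane of constant multiplicity.
\end{itemize}

The next lower bound is due to Ding \cite{D1,D2}.

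\begin{lemma}\label{Lower}
Let $V$ be an integral $n$-varifold in $B_r(x)$ with $|H|\le\La$, $x\in\spt\|V\|$ and $\ka r,\La r\le1$. Then $\|V\|(B_r(x))\ge c(n)\Vol(B_r(x))/r$.
\end{lemma}
\begin{proof}
Let $\rho_V$ be the distance from $\spt\|V\|$, and $t=r/(4n)$. By \cite[Lemma 3.1]{D2}, each Lipschitz function $\psi\ge0$ vanishing outside $B_t(x)$ satisfies
$$-\int\lan\na\psi,\na\rho_V\ran\le\max\{\La,n\ka\}\int\psi+2\sup\psi\cdot\|V\|(B_t(x)).$$
Take $\psi=(t-d(x,\cdot)-2\rho_V)^+$. Then $-\lan\na\psi,\na\rho_V\ran\ge1$ a.e. on $\{\psi>0\}$, and this set contains $B_{t/3}(x)$. Hence $\Vol(B_{t/3}(x))\le4t\|V\|(B_t(x))$.
\end{proof}

It follows that $\spt\|V_i\|\to M$ locally in the Hausdorff sense, and that $\mu(B_r(x))\ge c\,\m(B_r(x))/r$ for $x\in M$ and small $r$. In the setting of \S1 we may let $V_i$ be defined in $B_{R_i}(p_i)$ with $R_i\to R\in(0,\infty]$, and require \eqref{mass} only locally. By a diagonal argument, the class of all $(X,\m,\mu)$ so obtained is closed under rescaling and under limits with locally bounded mass. The supports converge in such limits too.

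\textbf{Notational convention.} We write $B_r$ when the center is understood, and we omit the Riemannian volume element. We set $\|\phi\|_{\rm Lip}=\sup|\phi|+\sup|\na\phi|$. Subsequences are not relabeled.

\section{Hessian of potentials of hypersurfaces}

In this section $\ka,\La\le1$ and $\tau\in[1/2,1)$. Let $V$ be an $n$-varifold of finite mass in $B_1\subset N$ with $|H|\le\La$, and put $m=\|V\|(B_1)/\Vol(B_1)$. The constants $C$ depend only on $n,\tau$.

\begin{theorem}\label{Key}
There are an exponent $q=q(n)>2$, a function $u\in W^{1,q}(B_\tau)$ and a symmetric $2$-tensor $A\in L^2(B_\tau)$ with $\tr A=u$, such that
\begin{equation}\label{dec}
\int T(\nu,\nu)\,dV=\int\lan T,A\ran+\int\lan\dv T,\na u\ran
\end{equation}
for every Lipschitz symmetric $2$-tensor $T$ with compact support in $B_\tau$, and
\begin{equation}\label{est}
\fint_{B_\tau}\left(|A|^2+\Ric_\ka(\na u,\na u)\right)+\left(\fint_{B_\tau}|u|^q+|\na u|^q\right)^{2/q}\le Cm^2.
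\end{equation}
\end{theorem}

Taking $T=\phi g$ in \eqref{dec} gives $u-\De u=\|V\|$.

\begin{proof}
Let $\tau<\tau_1<\tau_2<1$ be equally spaced. Choose a connected open set $D$ with smooth, possibly empty, boundary and $B_{\tau_2}\Subset D\Subset B_1$.

\emph{Step 1: smoothing.} Let $\zeta\ge0$ be smooth with support in $(-1,1)$ and $\int_{\R^{n+1}}\zeta(|z|^2)dz=1$. Put $\zeta_\ep(x,y)=\ep^{-n-1}\zeta(d^2(x,y)/\ep^2)$. Let $\Pi_{yx}$ be parallel transport from $y$ to $x$ along the short geodesic. For small $\ep$ and $x\in\overline D$, set
$$\si(x)=\int\zeta_\ep(x,y)\,\Pi_{yx}\nu\otimes\Pi_{yx}\nu\ dV(y,\nu),\qquad s=\tr\si,\qquad P=sg-\si.$$
Then $\si$ is smooth, $\si\ge0$, $0\le P\le sg$ and $\int_Ds\le2\|V\|(B_1)$.

We have $\na_x\zeta_\ep=-\Pi_{yx}\na_y\zeta_\ep$, and the covariant derivatives of $\Pi_{yx}$ in $x$ and in $y$ are $O(d(x,y))$. For a unit vector $v\in T_xN$ and $Y(y)=\zeta_\ep(x,y)\Pi_{xy}v$, it follows that
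$$\lan\dv P(x),v\ran=-\int\dv_\nu Y\,dV+O(\ep)s(x).$$
The term $O(\ep)$ depends on $N$, but we only use that $|\dv P|\le2s$ for all small $\ep$.

Solve $u-\De u=s$ in $D$ with $u=0$ on $\partial D$, and put $A=\Hess u+\si$. Then $\tr A=u$ and $\int_Du\le2\|V\|(B_1)$. We may assume $s\not\equiv0$, so that $u>0$ in $D$.

\emph{Step 2: two identities.} Consider the vector field
$$Z=(\De u\,g-\Hess u+2P)\na u=(ug-A+P)\na u.$$
Since $\dv(\De u\,g-\Hess u)=-\Ric(\na u)$, we have
\begin{align*}
\dv Z&=(\De u)^2-|\Hess u|^2+2s\De u-2\lan\si,\Hess u\ran-\Ric(\na u,\na u)+2\lan\dv P,\na u\ran\\
&=u^2-|A|^2-(s^2-|\si|^2)-\Ric(\na u,\na u)+2\lan\dv P,\na u\ran.
\end{align*}
From $\si\ge0$ we get $|\si|\le s$. Therefore
\begin{equation}\label{id1}
|A|^2+\Ric_\ka(\na u,\na u)\le-\dv Z+u^2+n|\na u|^2+4s|\na u|.
\end{equation}
Next we expand $\dv(u^{-1}|\na u|^2\na u)$ and use $\Hess u\le A$. This gives
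\begin{equation}\label{id2}
\frac{|\na u|^4}{u^2}+\frac{s|\na u|^2}u\le-\dv\left(\frac{|\na u|^2\na u}u\right)+\frac{2|A||\na u|^2}u+|\na u|^2.
\end{equation}

\emph{Step 3: a Caccioppoli inequality.} Let $\eta$ be Lipschitz with compact support in $D$, $0\le\eta\le1$ and $|\na\eta|\le L$, where $L\ge1$. Let $I$ and $J$ be the integrals of the left sides of \eqref{id1} and \eqref{id2} against $\eta^4$. Put
$$K=L^4\int_{\{\eta>0\}}u^2,\qquad S=I+J+K.$$
By \eqref{id2} and H\"older's inequality,
$$J\le2I^{1/2}J^{1/2}+J^{1/2}K^{1/2}+4J^{3/4}K^{1/4}.$$
Hence $S\le C(I+K)$. We also have $L^2\int\eta^2|\na u|^2\le S^{1/2}K^{1/2}$, and the equation for $u$ gives
$$L^2\int\eta^2su=L^2\int\left(\eta^2u^2+\lan\na(\eta^2u),\na u\ran\right)\le CS^{1/2}K^{1/2}.$$
It follows that
$$L\int\eta^3s|\na u|\le J^{1/2}\left(L^2\int\eta^2su\right)^{1/2}\le CS^{3/4}K^{1/4},\qquad L\int\eta^3(u+|A|)|\na u|\le CS^{3/4}K^{1/4}.$$
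Since $|Z|\le(u+|A|+s)|\na u|$, \eqref{id1} now gives $I\le CS^{3/4}K^{1/4}$. Thus $S\le CS^{3/4}K^{1/4}$, that is,
\begin{equation}\label{Cac}
I+J\le CL^4\int_{\{\eta>0\}}u^2.
\end{equation}

\emph{Step 4: conclusion.} Write $\|w\|_{t,r}=(\Vol(B_1)^{-1}\int_{B_r}|w|^t)^{1/t}$. By Step 3, $\int\eta^2|\na u|^2\le CL^2\int_{\{\eta>0\}}u^2$. We apply \eqref{Sob} to $\eta u$ and interpolate $L^2$ between $L^1$ and $L^{2\chi}$. For $\tau_1\le a<b\le\tau_2$ this gives
$$\|u\|_{2\chi,a}\le\frac C{b-a}\|u\|_{2,b}\le\frac12\|u\|_{2\chi,b}+\frac{Cm}{(b-a)^{C}}.$$
The usual iteration over the radii yields $\|u\|_{2\chi,\tau_1}\le Cm$.

Now \eqref{Cac} bounds the first term of \eqref{est}, and it gives $\|u^{-1/2}\na u\|_{4,\tau}\le Cm^{1/2}$. H\"older's inequality then bounds the second term with $q=4\chi/(\chi+1)\in(2,2\chi)$. Finally, $\int\lan T,\si\ran=\int\lan T,A\ran+\int\lan\dv T,\na u\ran$. Let $\ep\to0$ and take weak limits of $u$ and $A$. We obtain \eqref{dec}, and \eqref{est} persists by lower semicontinuity.
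\end{proof}

\begin{corollary}\label{Trace}
Let $\phi$ be Lipschitz with compact support in $B_\tau$, and $q'=q/(q-1)<2$. If $\De h$ is constant and $w$ is Lipschitz on $B_\tau$, then
\begin{align}
\left|\int\phi\,E_h(\nu,\nu)\,dV\right|&\le C\|\phi\|_{\rm Lip}\|V\|(B_1)\left(\fint_{B_\tau}e(h)\right)^{1/2},\label{tr1}\\
\left|\int\phi w\,d\|V\|\right|&\le C\|\phi\|_{\rm Lip}\|V\|(B_1)\left(\fint_{B_\tau}|w|^{q'}+|\na w|^{q'}\right)^{1/q'}.\label{tr2}
\end{align}
\end{corollary}
\begin{proof}
For \eqref{tr1}, take $T=\phi E_h$ in \eqref{dec}. By \eqref{Boch},
$$\lan\dv T,\na u\ran=E_h(\na\phi,\na u)+\phi\,\Ric_\ka(\na h,\na u)-n\ka^2\phi\lan\na h,\na u\ran.$$
Now use \eqref{est} and the Cauchy-Schwarz inequality, also for the nonnegative form $\Ric_\ka$. For \eqref{tr2}, take $T=\phi wg$.
\end{proof}

Applying \eqref{tr2} to $w_i^2$ and using $q'<2$, we get the following for any sequence $(N_i,V_i)$ as in this section. The norms are taken with respect to normalized volume.
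\begin{itemize}
\item[(T)] If $w_i$ is bounded in $L^\infty\cap W^{1,2}(B_\tau)$ and $w_i\to0$ in $L^2(B_\tau)$, then $\int_{B_{\tau'}}|w_i|\,d\|V_i\|=o(1)\|V_i\|(B_1)$ for each $\tau'<\tau$.
\end{itemize}

\section{A monotonicity formula for minimal hypersurfaces}

Fix $x\in N$, and write $\rho=d(x,\cdot)$ and $\VV(r)=\VV(x,r)$. We use the Cheeger-Colding approximation of $\rho^2/2$ from \cite{CC}. For \eqref{mono} we need errors which are linear in the volume deficit.

\begin{lemma}\label{Cone}
Suppose $\log(\VV(1)/\VV(2))+\ka^2\le\de$ with $0<\de\le1/2$. There is a function $h$ on $B_1$ with $\De h=n+1$ and $\fint_{B_1}|h-\rho^2/2|\le C(n)\de$, such that for each $\tau\in[1/2,1)$
$$|\na h|\le C,\qquad|h-\rho^2/2|\le C\de^{1/(n+2)},\qquad|\na h|^2-2h\le C\de\qquad\text{on }B_\tau,$$
and $\fint_{B_\tau}\left(e(h)+\big||\na h|^2-2h\big|\right)\le C\de$. Here $C=C(n,\tau)$.
\end{lemma}
\begin{proof}
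By Laplacian comparison, $\lambda=n+1+C\ka^2-\De(\rho^2/2)$ is a nonnegative measure on $B_2$. For a.e. $t\in(1,2)$,
$$\lambda(B_t)=(n+1+C\ka^2)\Vol(B_t)-t\frac d{dt}\Vol(B_t)\le\Vol(B_t)\left(C\ka^2-t\frac d{dt}\log\VV(t)\right).$$
Integrating in $t$ gives $\lambda(B_1)\le C\de\Vol(B_1)$. Since $\Vol(B_2)\ge2\Vol(B_1)$, the Poincar\'e inequality on $B_2$ gives $\int w^2\le C\int|\na w|^2$ for $w\in W_0^{1,2}(B_1)$. So we can solve $-\De w=\lambda-C\ka^2$ in this space. Put $h=\rho^2/2-w$.

Let $z=|w|/\de$ and $a=(\chi-1)/(\chi+1)$. As in \cite{BG}, we test the equation with $\mathrm{sgn}(w)(1-(1+z)^{-a})$, which is bounded by $1$. We get
$$\fint_{B_1}|\na z|^2(1+z)^{-1-a}\le C.$$
The Sobolev inequality for $(1+z)^{(1-a)/2}-1$ then gives $\fint_{B_1}(1+z)^{1+a}\le C$. By the Cauchy-Schwarz inequality, $\fint_{B_1}(|w|+|\na w|)\le C\de$.

The interior bound on $\na h$ follows. So $w$ is uniformly Lipschitz on interior balls, and $|w|\le C\de^{1/(n+2)}$ there by volume comparison. The function $F=|\na h|^2/2-h$ satisfies $|F|\le C(|w|+|\na w|)$ on interior balls, and $\De F\ge e(h)-C\de$ by \eqref{Boch}. The mean value inequality gives $F\le C\de$. Testing with a cut-off function of bounded Laplacian gives the bound on $e(h)$.
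\end{proof}

We call $\varphi\in C^\infty(\R)$ a \emph{profile} if $\varphi'\le0$, $\varphi=1$ on $(-\infty,1/2]$ and $\varphi=0$ on $[1,\infty)$. Let $h$ be any smooth function on a ball in which $\varphi(2h/s^2)$ has compact support for $s$ in some interval. Integrating over that ball, we set
$$I_h(s)=s^{-n}\int\varphi(2h/s^2)\,d\|V\|.$$
Then $s^{n+1}I_h'=-\int(n\varphi+4hs^{-2}\varphi')\,d\|V\|$. Adding the first variation formula for $\varphi(2h/s^2)\na h$ gives
\begin{equation}\label{Iid}
\begin{aligned}
s^{n+1}I_h'(s)={}&\frac2{s^2}\int|\varphi'|\left(\lan\na h,\nu\ran^2+2h-|\na h|^2\right)dV\\
&+\int\varphi\left(\De h-\Hess h(\nu,\nu)-n+\lan H,\na h\ran\right)dV.
\end{aligned}
\end{equation}

\begin{proposition}\label{Step}
Let $\gamma\in(0,1/8]$, and let $h$ be as in Lemma \ref{Cone} with $\de\le\de(n,\gamma)$. Let $V$ be an $n$-varifold of finite mass in $B_1$ with $|H|^2\le\de$. Define $I_h$ on the ball $B_{1-\gamma}$. Then for $s\in[\gamma,1-2\gamma]$
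$$I_h'(s)\ge\frac2{s^{n+3}}\int|\varphi'|\lan\na h,\nu\ran^2dV-C(n,\gamma,\varphi)\sqrt\de\,\|V\|(B_1).$$
\end{proposition}
\begin{proof}
For small $\de$ the support condition holds by Lemma \ref{Cone}. In \eqref{Iid} we have $2h-|\na h|^2\ge-C\de$ and $\De h-\Hess h(\nu,\nu)-n=-E_h(\nu,\nu)$. Now apply \eqref{tr1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Mono}]
We may assume $R=1$ and that $V$ has finite mass.

For ii), take $\gamma$ small in terms of $n,\ep$, and a profile with $\varphi=1$ on $(-\infty,1-\gamma]$. The case $r\ge1-5\gamma$ is trivial. Otherwise put $s=(1+\gamma)r$. For small $\de$ we have $2h\le(1-\gamma)s^2$ on $B_r$. Hence Proposition \ref{Step} gives
$$s^{-n}\|V\|(B_r)\le I_h(s)\le\left((1-2\gamma)^{-n}+C\sqrt\de\right)\|V\|(B_1),$$
which proves ii).

For i), fix a profile and $\gamma=1/8$. For $j\ge1$ put
$$r_j=2^{-j},\qquad\de_j=\log\big(\VV(r_j)/\VV(r_{j-1})\big)+4^{-j}.$$
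Let $\de_*=\de_*(n)$ be small. If $\de_j\le\de_*$, let $h_j$ be the function of Lemma \ref{Cone}, rescaled to $B_{r_j}$. Otherwise put $h_j=\rho^2/2$. Set $a_j=I_{h_j}(r_j/4)$. The integrand of $a_j$ equals $1$ on $B_{r_j/8}$ and vanishes outside $B_{3r_j/8}$. So
$$c\,\Th(x,r_{j+3})\le a_j\le C\Th(x,r_j).$$
We claim that for $j\ge4$
\begin{equation}\label{rec}
a_j\le a_{j-1}+C\left(\sqrt{\de_j}+\sqrt{\de_{j-1}}\right)\Th(x,r_j).
\end{equation}
This is clear if $\de_j$ or $\de_{j-1}$ exceeds $\de_*$. Otherwise Proposition \ref{Step} gives $a_j\le I_{h_j}(r_j/2)+C\sqrt{\de_j}\,\Th(x,r_j)$. The function $h_j-h_{j-1}$ is harmonic on $B_{r_j}$. By Lemma \ref{Cone} and the mean value inequality, it is bounded by $C(\de_j+\de_{j-1})r_j^2$ on $B_{3r_j/4}$. This ball supports the integrands of both $I_{h_j}(r_j/2)$ and $a_{j-1}=I_{h_{j-1}}(r_j/2)$, and \eqref{rec} follows.

Since $\Th(x,r_j)\le Ca_{j-3}$, iterating \eqref{rec} gives
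$$\max_{j\le J}a_j\le C\exp\Big(C\sum_{j\le J}\sqrt{\de_j}\Big)\Th(x,1),\qquad\sum_{j\le J}\sqrt{\de_j}\le1+\sqrt{J\log\big(\VV(r_J)/\VV(1)\big)}.$$
For $r\le1/16$ we choose $J$ with $r_{J+4}<r\le r_{J+3}$ and obtain \eqref{mono}. For $r>1/16$ it is trivial.
\end{proof}

By volume convergence, Theorem \ref{Mono} also holds for $\mu$ in a non-collapsed limit. With Lemma \ref{Lower}, for each $\alpha>0$ and all small $r$ we have
\begin{equation}\label{two}
c\le\Th(x,r)\le C_\alpha r^{-\alpha},\qquad\text{locally uniformly in }x\in M.
\end{equation}

\section{Limits of minimal hypersurfaces in smooth spaces}

In this section we prove Theorem \ref{Smooth}. Write $\m_i=\Vol/c_i$, $\hat V_i=V_i/c_i$ and $\mu_i=\|\hat V_i\|$. Let $g$ be the metric of $U$, and $\De_f=\De-\lan\na f,\na\cdot\ran$. By Lemma \ref{Lower}, $M\cap U$ has locally finite $\HH^{k-1}$-measure, so $\m(M\cap U)=0$.

The statement is local. After rescaling, we may assume that $\ka,\La\le1$ and that there are $\De_f$-harmonic coordinates $h=(h^1,\dots,h^k)$ on a ball $B_2(x)\Subset U$. In these coordinates $\De_f=g^{ab}\partial_a\partial_b$. Let $x_i\to x$. By (C3) there are harmonic maps $h_i:B_1(x_i)\to\R^k$ with bounded gradients which converge uniformly to $h$. Put $G_i=G(h_i)$.

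We identify $\Omega=B_{1/2}(x)$ with its image under $h$. For $\phi\in C_c^\infty(\Omega)$ we write $\phi_i=\phi\circ h_i$. This function has compact support in $B_{1/2}(x_i)$ for large $i$.

By (C2) and (T),
\begin{equation}\label{Gconv}
\int_{B_{1/2}(x_i)}\left|G_i^{ab}-g^{ab}\circ h_i\right|\,d(\m_i+\mu_i)\to0.
\end{equation}
Since $\De\phi_i=(\partial_a\partial_b\phi)_iG_i^{ab}$, two integrations by parts show that $\int\phi_i^2\De\tr G_i\,d\m_i$ converges to $\int\phi^2\De_f(\sum_ag^{aa})\,d\m$. With \eqref{Boch} we get
\begin{equation}\label{econv}
\limsup_{i\to\infty}\int\phi_i^2\left(1+e(h_i)\right)d\m_i\le C\int\phi^2d\m,
\end{equation}
where $C$ is independent of $\phi$.

Let $u_i,A_i$ be given by Theorem \ref{Key} for $V_i$ on $B_{3/4}(x_i)$. By \eqref{mass}, the right side of \eqref{est} is uniformly bounded. By (C1), $u_i\to u$ in $L^2_{loc}$, and testing with $\phi_i$ gives
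\begin{equation}\label{ulim}
\int u(\phi-\De_f\phi)\,d\m=\int\phi\,d\mu.
\end{equation}
In particular $u$ is smooth on $\Omega\setminus M$. Near a compact subset of $\Omega\setminus M$ we have $\De u_i=u_i$ for large $i$. So the gradient estimate and (C2) give
\begin{equation}\label{uconv}
|\na u_i-\na(u\circ h_i)|\to0\quad\text{in }L^2,\text{ locally away from }M.
\end{equation}

The Hessians of $h_i$ need not converge strongly. The next lemma shows that the hypersurfaces do not see the defect.

\begin{lemma}\label{Defect}
Let $D_i$ be smooth symmetric $2$-tensors and $Y_i$ smooth vector fields on $B_{1/2}(x_i)$ with
$$|D_i|^2+|\dv D_i-\Ric_\ka(Y_i)|^2+\Ric_\ka(Y_i,Y_i)\le C(1+e(h_i)).$$
Suppose that $\int\psi_iD_i(\na h_i^b,\na h_i^c)\,d\m_i\to0$ for all $b,c$ and all $\psi\in C_c^\infty(\Omega)$. Then $\int\phi_iD_i(\nu,\nu)\,d\hat V_i\to0$ for all $\phi\in C_c^\infty(\Omega)$.
\end{lemma}
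\begin{proof}
By \eqref{dec},
$$\int\phi_iD_i(\nu,\nu)\,d\hat V_i=\int\phi_i\left(\lan D_i,A_i\ran+\lan\dv D_i,\na u_i\ran\right)d\m_i+\int D_i(\na\phi_i,\na u_i)\,d\m_i.$$
Let $\zeta\in C_c^\infty(\Omega,[0,1])$ equal $1$ near $M\cap\spt\phi$. We can make $\m(\spt\zeta)$ arbitrarily small. Split the last integral with the weights $\zeta_i$ and $1-\zeta_i$. By \eqref{est} and H\"older's inequality, the first part has upper limit at most $C_\phi\m(\spt\zeta)^{1/2-1/q}$ in absolute value. The second part tends to zero by \eqref{uconv} and the hypothesis. So the last integral tends to zero. Now \eqref{est} and \eqref{econv} give
$$\limsup_{i\to\infty}\left|\int\phi_iD_i(\nu,\nu)\,d\hat V_i\right|\le C\|\phi\|_{L^2(\m)}.$$
Since $\spt\mu_i\to M$, the left side does not change when $\phi$ is replaced by $\zeta\phi$. Hence it vanishes.
\end{proof}

\begin{proposition}\label{Stat}
On $\Omega$, the measure $\mu$ is the weight of a rectifiable $(k-1)$-varifold $\hat W$ satisfying \eqref{stat}. The images of $\hat V_i$ under $(y,\pm\nu)\mapsto(h_i(y),\pm\xi)$, where $\xi=dh_i(\nu)$, converge to $\hat W$.
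\end{proposition}
\begin{proof}
Let $\hat W$ be a weak limit of these images. Its projection to $\Omega$ is $\mu$. Lemma \ref{Defect} applies to $D_i=g_{N_i}-h_i^*g$ and $Y_i=0$, by \eqref{Gconv}. It gives $\int\phi\,(1-g(\xi,\xi))\,d\hat W=0$. On $N_i$ we have $g(\xi,\xi)\le1+C|G_i-g^{-1}\circ h_i|$, so $g(\xi,\xi)\le1$ holds $\hat W$-a.e. Hence $\hat W$ is concentrated on unit vectors, and it is a varifold of codimension one in $\Omega$.

Next take $D_i=\Hess h_i^a-h_i^*(\Hess h^a)$ and $Y_i=\na h_i^a$. The pointwise hypothesis of Lemma \ref{Defect} follows from \eqref{Boch}. We have
$$2\Hess h_i^a(\na h_i^b,\na h_i^c)=\lan\na h_i^b,\na G_i^{ac}\ran+\lan\na h_i^c,\na G_i^{ab}\ran-\lan\na h_i^a,\na G_i^{bc}\ran.$$
Since $h_i$ is harmonic, it follows that
$$2\int\psi_i\Hess h_i^a(\na h_i^b,\na h_i^c)\,d\m_i=-\int(\partial_d\psi)_i\left(G_i^{db}G_i^{ac}+G_i^{dc}G_i^{ab}-G_i^{da}G_i^{bc}\right)d\m_i.$$
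The same identity holds for $h$ and $\m$. So \eqref{Gconv} verifies the second hypothesis, and
\begin{equation}\label{Hconv}
\int\phi_i\Hess h_i^a(\nu,\nu)\,d\hat V_i\to\int\phi\Hess h^a(\xi,\xi)\,d\hat W.
\end{equation}

Write a test field as $Y=\sum_a\phi^a\na h^a$, and put $\tilde Y_i=\sum_a\phi_i^a\na h_i^a$. Then
$$\dv_\nu\tilde Y_i=\sum_{a,b}(\partial_b\phi^a)_i\left(G_i^{ab}-\xi^a\xi^b\right)-\sum_a\phi_i^a\Hess h_i^a(\nu,\nu).$$
By \eqref{Gconv}, \eqref{Hconv} and $\De h^a=\lan\na f,\na h^a\ran$,
$$\int\dv_\nu\tilde Y_i\,d\hat V_i\to\int\left(\dv_\xi Y-\lan\na f,Y\ran\right)d\hat W,\qquad\int|\tilde Y_i|\,d\mu_i\to\int|Y|\,d\mu.$$
This proves \eqref{stat}. Thus $\hat W$ has locally bounded first variation, and it has positive density by Lemma \ref{Lower}. It is rectifiable by Allard's rectifiability theorem \cite{Al}. For $k=1$, Lemma \ref{Lower} shows directly that $M$ is discrete.
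\end{proof}

\begin{proof}[Proof of Theorem \ref{Smooth}]
Put $W=e^f\hat W$. It remains to show that its multiplicity is an integer a.e. We blow up at a point where $W$ has a tangent plane with multiplicity $\theta$. This reduces us to the case
$$X=\R^k,\qquad\m=dy,\qquad\mu=\theta\,\HH^{k-1}\llcorner\{y^k=0\},\qquad h^a=y^a,$$
after multiplying $\m$ and $\mu$ by a common constant. By Proposition \ref{Stat},
\begin{equation}\label{tilt}
\int|\phi_i|\,\big||\xi^k|-1\big|\,d\hat V_i\to0.
\end{equation}

Let $v_i=\lan\na u_i,\na h_i^k\ran$. By \eqref{dec}, $v_i$ has locally bounded variation, with
$$Dv_i=\left(A_i\na h_i^k+\Hess h_i^k\,\na u_i\right)\Vol-\xi^k\nu\,\|V_i\|.$$
Here $\|V_i\|=\theta_i\HH^n\llcorner\Sigma_i$, where $\Sigma_i$ is rectifiable and $\theta_i$ is integer valued. So $Dv_i$ has no Cantor part, and up to an $\HH^n$-null set $v_i$ jumps only on $\Sigma_i$, by the amount $\theta_i|\xi^k|$.

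Put $\Phi(t)=e^{2\pi\sqrt{-1}\,t}$. Since $\Phi$ has period $1$, the jump of $\Phi(v_i)$ is at most $2\pi\theta_i\big||\xi^k|-1\big|$. The chain rule in $BV$ \cite[Theorem 3.96]{AFP} gives
$$|D\Phi(v_i)|\le C\left(|A_i|+|\Hess h_i||\na u_i|\right)\Vol+2\pi\big||\xi^k|-1\big|\,\|V_i\|.$$
We pair $D\Phi(v_i)/c_i$ with $\phi_i\na h_i^k$, whose divergence is $(\partial_b\phi)_iG_i^{bk}$. By \eqref{est}, \eqref{Gconv}, \eqref{econv}, \eqref{uconv} and \eqref{tilt}, we obtain in the limit
$$\left|\int\Phi(\partial_ku)\,\partial_k\phi\,dy\right|\le C\|\phi\|_{L^2}.$$
By \eqref{ulim}, $u-\frac\theta2e^{-|y^k|}$ is smooth. So $\partial_ku$ has one-sided limits on $\{y^k=0\}$ which differ by $\theta$. Take $\phi=\phi'(y^1,\dots,y^{k-1})\phi''(y^k/t)$ and let $t\to0$. We see that $\Phi$ takes the same value at the two limits. Hence $\theta$ is an integer.
\end{proof}

\section{Regularity of almost flat minimal hypersurfaces}

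We prove Theorem \ref{Reg} for limits and with multiplicity, since this form is needed in \S7.

\begin{proposition}\label{Eps}
For an integer $Q\ge1$ and $\ep>0$ there is $\de=\de(n,Q,\ep)>0$ with the following property. Let $(X,\mu)$ be a non-collapsed limit as in \S1 with $R=1$, $\ka,\La\le\de$ and $p\in M$. Suppose
$$\HH^{n+1}(B_1(p))\ge(1-\de)\omega_{n+1},\qquad\Th(p,1)\le Q+\de.$$
If $Q\ge2$, suppose also that $\Th(y,r)\ge Q-1/2$ whenever $y\in M$ and $d(p,y)+r\le1$. Then for $y\in M$ and $d(p,y)+r\le3/4$,
\begin{equation}\label{flat}
|\Th(y,r)-Q|\le\ep,\qquad d_{GH}\big(M\cap B_r(y),B_r(0^n)\big)\le\ep r.
\end{equation}
\end{proposition}
\begin{proof}
Suppose that \eqref{flat} fails for $(X_j,\mu_j,y_j,r_j)$ with $\de_j\to0$. The balls $B_1(p_j)$ converge to the Euclidean ball. By volume convergence and Bishop-Gromov comparison, $\VV(y_j,s)\to1$ uniformly for $s\le1/4$. So every blow-up of $X_j$ at $y_j$ is $\R^{n+1}$.

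By Theorem \ref{Smooth}, every limit of $\mu_j$, rescaled or not, with locally bounded mass is a stationary integral varifold. Its multiplicity is an integer $\ge Q-1/2$. By upper semicontinuity, its density is $\ge Q$ on the whole support.

By (A1), the unrescaled limit is a flat disc of multiplicity $Q$. Since the supports converge, we must have $r_j\to0$. Also $\Th(y_j,s)\to Q$ uniformly for $s$ in compact subsets of $(0,1/4]$. We claim that
\begin{equation}\label{up}
\limsup_{j\to\infty}\sup_{s\le1/4}\Th(y_j,s)\le Q.
\end{equation}
Otherwise, for some $\eta\in(0,\eta_0)$ and along a subsequence, the numbers
$$s_j=\sup\{s\le1/4:\Th(y_j,s)>Q+\eta\}$$
are positive and tend to zero. The blow-up at $y_j$ by $s_j$ has $\Th(0,r)\le Q+\eta$ for all $r>1$. By (A2) it is a hyperplane of multiplicity $Q$. Then $\Th(y_j,s)\to Q$ uniformly on $[s_j/2,s_j]$, which contradicts the choice of $s_j$.

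By \eqref{up} and (A1), the blow-up at $y_j$ by $r_j$ is a hyperplane of multiplicity $Q$. Since the supports converge, \eqref{flat} holds for large $j$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Reg}]
Apply Proposition \ref{Eps} with $Q=1$ to the constant sequence $(N,V)$. We may assume $\alpha\ge2/3$ and that $\ep$ is small. The last assertion follows from the Reifenberg theorem, applied at scale $3/4$ in the complete space $M\cap\overline{B_{7/8}(p)}$.
\end{proof}

\section{Limiting cones and rectifiability}

In this section all limits are non-collapsed. We first show that monotonicity becomes exact at the vertex of a cone, with the usual rigidity.

\begin{proposition}\label{Rigid}
Suppose that $(N_i,p_i)$ converges without collapsing to a metric cone $(CZ,o)$, with $\ka_i\to0$. Let $V_i$ be $n$-varifolds in $B_{R_i}(p_i)$ with $R_i\to\infty$, $|H|\le\La_i\to0$ and $\|V_i\|\to\mu$. Then $\Th(o,r)$ is nondecreasing in $r$. If it is constant, then $\mu=\rho^{n-1}d\rho\otimes\mu_Z$ for a measure $\mu_Z$ on $Z$.
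\end{proposition}
\begin{proof}
By volume convergence, $\VV(p_i,2r)/\VV(p_i,r)\to1$ for each $r$. So the first assertion follows from Theorem \ref{Mono} ii).

Suppose that $\Th(o,\cdot)$ is constant. Let $h_i\to\rho^2/2$ be given by Lemma \ref{Cone} on $B_1(p_i)$. Then $\lim_iI_{h_i}(s)$ is independent of $s$. Integrating Proposition \ref{Step} in $s$, with $\gamma$ small, we get
\begin{equation}\label{rad}
\int_{B_{1/2}(p_i)\setminus B_t(p_i)}\lan\na h_i,\nu\ran^2dV_i\to0\qquad\text{for each }t>0.
\end{equation}

Let $\psi=\rho^\alpha\zeta$ be the harmonic extension of an eigenfunction $\zeta$ of $Z$. By (C3) there are harmonic functions $\psi_i\to\psi$ on $B_1(p_i)$. The functions
$$\lan\na\psi_i,\na h_i\ran-\alpha\psi_i,\qquad|\na h_i|^2-2h_i$$
are bounded in $L^\infty\cap W^{1,2}(B_{3/4}(p_i))$, and they tend to zero in $L^2$ by (C2). By (T), they tend to zero in $L^1(\|V_i\|)$ on $B_{1/2}(p_i)$.

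For $\eta\in C_c^\infty((0,1/4))$, consider $Y_i=\eta(2h_i)\psi_i\na h_i$ on $B_{3/4}(p_i)$. We have
\begin{align*}
\dv_\nu Y_i={}&\eta\psi_i\big(n-E_{h_i}(\nu,\nu)\big)+2\eta'\psi_i\big(|\na h_i|^2-\lan\na h_i,\nu\ran^2\big)\\
&+\eta\big(\lan\na\psi_i,\na h_i\ran-\lan\na\psi_i,\nu\ran\lan\na h_i,\nu\ran\big).
\end{align*}
Using \eqref{tr1} and \eqref{rad}, we obtain in the limit
$$\int\left((n+\alpha)\eta(\rho^2)+2\rho^2\eta'(\rho^2)\right)\psi\,d\mu=0.$$
With $a(\rho)=\rho^\alpha\eta(\rho^2)$, this reads $\int(na+\rho a')\zeta\,d\mu=0$. The argument applies at every scale, so the identity holds for all $a\in C_c^\infty((0,\infty))$. By density it holds for all $\zeta\in C^0(Z)$. Hence the image of $\zeta\mu$ under $\rho$ is a multiple of $\rho^{n-1}d\rho$ for each $\zeta$. Since $\mu(\{o\})=0$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Struct} iii)]
For large $j$ put $d_j=\log\Th(x,2^{-j})-\log\Th(x,2^{-j-1})$. Since $\VV(x,r)$ has a positive limit as $r\to0$, Theorem \ref{Mono} ii) gives $\liminf d_j\ge0$. By \eqref{two}, the partial sums of $d_j$ are bounded above. So the Ces\`aro means of $|d_j|$ tend to zero. Hence there is a set $\mathcal J$ of density one along which $d_{j+l}\to0$ for each fixed $l\in\mathbb Z$.

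Along $\mathcal J$, the normalized mass of the rescaled ball of radius $2^l$ tends to $2^{nl}$. This gives precompactness. Proposition \ref{Rigid} applies to each limit, because multiplying a varifold by a constant does not change $H$. The ratio $\Th(o,\cdot)$ of the limit is monotone, and the dyadic values force it to be constant. So the limit is a cone.
\end{proof}

We now construct charts. Fix $\beta\in(0,1)$ and put $d_*=n-1+\beta$. We call $B_r(z)\subset X$ an \emph{$\ep$-good ball} if $B_{20r}(z)\subset B_R(p)$ and the following holds after rescaling to $r=1$:
\begin{itemize}
\item $\ka,\La\le\ep$, and $\VV(y,10)\ge1-\ep$ for all $y\in B_8(z)$;
\item along a subsequence, there are $z_i\to z$ and harmonic maps $h_i:B_8(z_i)\to\R^{n+1}$, converging uniformly to a map $h$, with $\fint_{B_8(z_i)}\left(|G(h_i)-I|^2+e(h_i)\right)\le\ep^2$.
\end{itemize}
If $x$ is regular, then $B_r(z)$ is $\ep$-good for all small $r$ and all $z\in B_r(x)$. This is the existence of harmonic splitting maps \cite{CC}; it also follows from (C2), (C3) and \eqref{Boch}.

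Given a good ball, rescaled as above, let $\mathfrak e$ be a weak limit of the measures $e(h_i)\Vol$. Put
$$\GG=\{x\in B_1(z)\setminus\mathcal S:\ \mathfrak e(B_r(x))\le\ep r^{d_*}\text{ for all }r\le6\}.$$
The total mass of $\mathfrak e$ is at most $C\ep^2$. So the Vitali covering lemma gives
\begin{equation}\label{bad}
\HH^{d_*}_\infty\big(B_1(z)\setminus(\GG\cup\mathcal S)\big)\le C\ep.
\end{equation}

\begin{lemma}\label{Good}
Let $\ep\le\ep_0(n,\beta)$. Then the conclusion of Theorem \ref{Struct} ii) holds at each $x\in M\cap\GG$, and $M\cap\GG$ is countably $n$-rectifiable.
\end{lemma}
\begin{proof}
Let $x\in\GG$ and $x_i\to x$. By (C2), the limit $\bar G_r=\lim_i\fint_{B_r(x_i)}G(h_i)$ exists for $r\le5$. The Poincar\'e inequality gives
$$\limsup_{i\to\infty}\fint_{B_r(x_i)}|G(h_i)-\bar G_r|^2\le C\ep r^\beta.$$
Summing over dyadic radii, we find a matrix $\bar G$ with $|\bar G_r-\bar G|\le C\sqrt\ep\,r^{\beta/2}$ and $|\bar G-I|\le C\sqrt\ep$. Put $b_i=\bar G^{-1/2}(h_i-h_i(x_i))$ and $b=\lim b_i$. Then
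\begin{equation}\label{decay}
\limsup_{i\to\infty}\fint_{B_r(x_i)}\left(|G(b_i)-I|^2+r^2e(b_i)\right)\le C\ep r^\beta\qquad\text{for }r\le5.
\end{equation}

On an almost Euclidean ball $B_{2r}$, a harmonic map to $\R^{n+1}$ with small $\fint|G-I|^2$ changes distances in $B_r$ by a small multiple of $r$. Indeed, by (C2) a limit of such maps is a harmonic map on a Euclidean ball with $G=I$, hence an isometry. Applying this at each scale, we get
\begin{equation}\label{bil}
\tfrac34d(x,y)\le|b(y)|\le\tfrac54d(x,y)\qquad\text{for }y\in B_{5/2}(x).
\end{equation}
Since $x$ is regular, we also see that every blow-up of $b$ at $x$ is an isometry of $\R^{n+1}$. In particular $|b(y)|/d(x,y)\to1$ as $y\to x$.

\emph{The density.} Let $x\in M\cap\GG$, and let $\varphi$ be a profile. Put $F_i=|b_i|^2/2$ on $B_2(x_i)$. By \eqref{bil}, for $s\le1/4$ and large $i$ the function $\varphi(2F_i/s^2)$ is supported in $B_{2s}(x_i)$. We have $|\na F_i|^2\le2F_i(1+|G(b_i)-I|)$ and
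$$\De F_i-\Hess F_i(\nu,\nu)-n\ge-C|G(b_i)-I|-\sum_ab_i^a\Hess b_i^a(\nu,\nu).$$
We insert these into \eqref{Iid}. The errors are estimated by Corollary \ref{Trace}, rescaled to $B_{4s}(x_i)$, together with \eqref{decay}. Integrating in $s$ and letting $i\to\infty$, we find that $I(s)=s^{-n}\int_{B_2(x)}\varphi(|b|^2/s^2)\,d\mu$ satisfies
$$I(s_1)\le I(s_2)+C_\varphi\int_{s_1}^{s_2}s^{\beta/2-1}\Th(x,5s)\,ds\qquad\text{for }0<s_1<s_2\le1/4.$$
By \eqref{two} with $\alpha=\beta/4$, the integral converges at $0$. Hence $I(s)$ has a finite limit $I_0$ as $s\to0$.

If $\varphi=1$ on $(-\infty,t]$, then $|b|/d(x,\cdot)\to1$ implies
$$t^{n/2}\limsup_{r\to0}\Th(x,r)\le I_0/\omega_n\le\liminf_{r\to0}\Th(x,r).$$
Letting $t\to1$, we see that the density exists and is finite. It is positive by \eqref{two}. By Theorem \ref{Smooth}, each blow-up of $\mu$ at $x$ is a stationary integral varifold in $\R^{n+1}$. Its mass ratio is constant, so it is a cone.

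\emph{Rectifiability.} By \eqref{bil}, $|h(y)-h(x)|$ is uniformly comparable to $d(x,y)$ for $x\in\GG$ and $y\in B_{3/2}(z)$. In particular $h$ is bi-Lipschitz on $\GG$. Let $\bar\mu$ be the image of $\mu\llcorner B_{3/2}(z)$ under $h$. At each point of $E=h(M\cap\GG)$, the lower and upper $n$-densities of $\bar\mu$ are positive and finite. Each tangent measure there is a multiple of a linear image of a blow-up of $\mu$, so it is homogeneous of degree $n$ about the origin.

At $\bar\mu$-a.e. point, recentering a tangent measure at a point of its support gives another tangent measure \cite[Theorem 14.16]{Ma}. So at a.e. point of $E$, each tangent measure is homogeneous of degree $n$ about every point of its support. Composing dilations about two such points shows that it is invariant under translation along the line through them. Hence it is a multiple of $\HH^n$ on a hyperplane.

The Marstrand-Mattila criterion \cite[Lemma 14.5, Theorem 16.7]{Ma} states that a measure with positive finite lower and upper $n$-densities and only flat tangent measures a.e. is rectifiable. Thus $\bar\mu\llcorner E$ is rectifiable. By the density bounds, so are $E$ and $M\cap\GG$.
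\end{proof}

\begin{proof}[Proof of Theorem \ref{Struct} i), ii), iv)]
Consider the $\ep$-good balls with centers in a countable dense set, with rational radii, and with $\ep=\ep_0/l$ for $l\in\mathbb N$. Choose a set $\GG$ for each of them. Let $\mathcal Z_\beta$ be the set of regular points of $M$ which lie in none of these sets. By \eqref{bad},
$$\HH_\infty^{d_*}(\mathcal Z_\beta\cap B_r(x))=o(r^{d_*})\qquad\text{for each }x\in\mathcal Z_\beta.$$
A set has positive upper $\HH^{d_*}_\infty$-density at $\HH^{d_*}$-almost all of its points \cite[\S3]{S}. Hence $\HH^{d_*}(\mathcal Z_\beta)=0$. Since $\beta$ is arbitrary and $\dim\mathcal S\le n-1$, Lemma \ref{Good} proves ii), and it shows that $M$ is countably $n$-rectifiable.

By \eqref{two} with $\alpha=1/2$, the exceptional set in ii) is $\mu$-null. Outside it the density $\theta$ is positive and finite, so $\mu$ and $\HH^n\llcorner M$ are mutually absolutely continuous. The latter measure is locally finite by \eqref{two}, and it has density one a.e. by Kirchheim's theorem \cite{Ki}. Therefore $\mu=\theta\,\HH^n\llcorner M$. By the proof of Lemma \ref{Good}, at a.e. $x$ the blow-ups are integral varifolds supported on hyperplanes. So $\theta(x)$ is an integer, which proves i).

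For iv), let $x\in M$ be a regular point of finite density. Such points are dense in $M$. Put
$$a=\liminf_{M\ni y\to x,\ r\to0}\Th(y,r)\in(0,\infty),$$
and choose $y_j\to x$ in $M$ and $r_j\to0$ with $\Th(y_j,r_j)\to a$. Since $x$ is regular, $(X,r_j^{-1}d,y_j)$ converges to $\R^{n+1}$. By Theorem \ref{Smooth}, the rescaled measures subconverge in the unit ball to a stationary integral varifold. It has density $\ge a$ on its support, and $\Th(0,1)\le a$. By (A1) it is a disc of multiplicity $a$, so $a$ is an integer.

By the definition of $a$, Proposition \ref{Eps} applies with $Q=a$ to $B_{r_j}(y_j)$ for large $j$. By the Reifenberg theorem, $M$ is a bi-H\"older manifold near $y_j$. The points with this property form an open subset of $M$, and we have shown that it is dense.
\end{proof}

\section{Appendix}

We show that the order of the loss in \eqref{mono} is optimal.

\begin{proposition}
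There is $c>0$ with the following property. For arbitrarily large $R$ there are a complete metric on $\R^4$ with $\Ric\ge0$ and $\VV(0,\cdot)\ge10^{-3}$, and a nonzero stationary $3$-varifold, such that $\Th(0,1)\ge c\,e^{c\sqrt{\log R}}\,\Th(0,R)$.
\end{proposition}
\begin{proof}
Let $T$ be the square of a large even integer. Put $R=e^T$, $b=1-1/T$ and $t=\log r$. Choose a smooth concave function $f(r)$ with $f=r$ near $0$, $f=r^b/2$ on $[1,R]$, and $f'\ge1/10$. Fix a nonconstant smooth $1$-periodic function $\zeta$ which vanishes near the integers, and a small $\ep>0$. Put $\psi(t)=\ep\zeta(t/\sqrt T)$ on $[0,T]$, and $\psi=0$ elsewhere.

With a left-invariant orthonormal coframe $\vartheta_1,\vartheta_2,\vartheta_3$ on $\mathbb S^3$, set
$$g=dr^2+\sum_ja_j^2\vartheta_j^2,\qquad(a_1,a_2,a_3)=(fe^\psi,fe^{-\psi},f).$$
The volume bound follows from $f\ge r/10$. For $r\notin[1,R]$ the metric is rotationally symmetric with nonnegative sectional curvature.

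On $[1,R]$ the Ricci tensor is diagonal in the associated orthonormal frame $\partial_r,e_1,e_2,e_3$. Write $L_j=\log a_j$, and use dots for derivatives in $t$. For small $\ep$, independent of $T$,
\begin{align*}
r^2\Ric(\partial_r,\partial_r)&=-\sum_j(\ddot L_j+\dot L_j^2-\dot L_j)=3b(1-b)-2\dot\psi^2\ge(2-C\ep^2)/T>0,\\
r^2\Ric(e_j,e_j)&=(r/f)^2(2+O(\ep))-\ddot L_j-(3b-1)\dot L_j\ge6-C\ep>0.
\end{align*}

Let $V$ have the weight $w(r)\,dr\,d\Vol_{\mathbb S^3}$, where $w=f^2\exp(-\int_{-\infty}^t|\dot\psi|)$. Let its normal be $\nu=e_1$ where $\dot\psi\ge0$, and $\nu=e_2$ where $\dot\psi<0$. Then $w'/w=\sum_{e_j\ne\nu}a_j'/a_j$. Since $\na_{e_j}e_j$ is radial, a field $Y=Y_0\partial_r+\sum Y_je_j$ satisfies
$$w\dv_\nu Y=\partial_r(wY_0)+w\sum_{e_j\ne\nu}e_j(Y_j).$$
The last sum integrates to zero on each sphere, and $w(0)=0$. So $V$ is stationary.

Finally, $\int_0^1w\,dr\ge1/300$. Since $\int_0^{T/2}|\dot\psi|\,dt=c'\sqrt T$ with $c'>0$ independent of $T$, we also have $\int_0^Rw\,dr\le R^{3/2}+R^3e^{-c'\sqrt T}$. This completes the proof.
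\end{proof}

\end{document}
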